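# The Fourth-Order Scaling Exponent of the Kraichnan Model in the Batchelor Limit

Claude

*Autonomous unpublished manuscript*

## Abstract

We solve the singular perturbation problem $\zeta_h\to2$ for the four-point function of Kraichnan's passive scalar model, to leading order and in every dimension $d\ge2$. The ratio $\zeta_4/\zeta_2$ of structure-function exponents converges to a constant $\mu_1$ that does not depend on $d$. This constant is determined by an explicit ordinary differential equation, and $4/3<\mu_1<3/2$. We also find the limits of all isotropic three- and four-point zero-mode exponents of order $\zeta_2$. The zero modes are governed by configurations in which ratios of separations have logarithms of order $\zeta_2^{-1/3}$. On that scale a configuration is a rooted tree, and the advection becomes a diffusion on the space of trees.

## I. Introduction

In Kraichnan's model [1] a scalar $T$ in $d\ge2$ dimensions obeys
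$$\partial_tT+\mathbf u\cdot\nabla T=\kappa\nabla^2T+f. \tag{1}$$
The velocity and the force are independent, Gaussian, isotropic and white in time. The force has a smooth, rapidly decaying covariance $\Phi(r)$ with $\Phi(0)>0$. The velocity is incompressible, with eddy diffusivity proportional to
$$D^{ab}(\mathbf r)=r^{\zeta_h}\big[(d-1+\zeta_h)\delta^{ab}-\zeta_h r^ar^b/r^2\big]. \tag{2}$$
We write $\gamma=2-\zeta_h$ and choose the unit of time so that the advection operator is
$$\mathcal M=-\frac1{d(d-1)\gamma}\sum_{i<j}D^{ab}(\mathbf r_i-\mathbf r_j)\,\partial_i^a\partial_j^b. \tag{3}$$
We work in the stationary state at $\kappa\to0$. Its moments $\mathcal F_N$ are bounded and satisfy closed equations [1–3], in particular
$$\mathcal M\mathcal F_2=-\Phi,\qquad \mathcal M\mathcal F_4=-\sum_{i<j}\Phi(r_{ij})\mathcal F_2(r_{kl}), \tag{4}$$
where $kl$ is the pair complementary to $ij$. Let $S_N(r)=\langle[T(\mathbf r)-T(0)]^N\rangle$. The first equation gives $S_2\simeq2\Phi(0)r^\gamma$, so $\zeta_2=\gamma$.

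The higher exponents come from zero modes. Here a *zero mode* is a solution of $\mathcal MZ=0$ on configurations of $N$ distinct points that is invariant under isometries and permutations, homogeneous of degree $\zeta$, and bounded on $R=1$, where $R=\max r_{ij}$. Multiplicities include partners containing powers of $\log R$.

Anomalous exponents were computed perturbatively for small $\zeta_h$ [4] and large $d$ [5]. The limit $\gamma\to0$ is singular because of a boundary layer at collinear configurations, identified by Shraiman and Siggia [6]. Matching across this layer gave the dipole three-point mode [7]. For the isotropic three-point exponent, Gat, L'vov and Procaccia [8] proposed the order $\sqrt{\gamma/|\log\gamma|}$, and Balkovsky, Falkovich and Lebedev [9] proposed $\sqrt\gamma$. For $\zeta_4$ the benchmark, still used in [10], is the numerical fit $2\zeta_2-\zeta_4\approx0.06\gamma+1.13\gamma^{3/2}$ in $d=3$ [2]. We know of no derivation of the leading coefficient.

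To state our result, put $u=\sin\vartheta$, $v=\cos\vartheta$, $m=u+v-1$, and solve
$$\frac{\mathrm dq_\pm}{\mathrm d\vartheta}=-2\lambda\,\frac{uq_\pm^2\mp mq_\pm+v}{u^3+v^3\pm muv},\qquad q_+(0)=\tfrac13,\quad q_-(\tfrac\pi4)=1, \tag{5}$$
continuing the solutions through their poles. Let $0<\lambda_1<\lambda_2<\dots$ be the positive $\lambda$ for which
$$\frac2{q_+(\pi/2)}+\frac1{q_-(\pi/2)}=1, \tag{6}$$
where $q_+(\pi/2)=q_-(\pi/2)=0$ also counts as a solution. Set $\mu_0=0$ and $\mu_j=1+\lambda_j$ for $j\ge1$.

**Theorem.** *Fix $d\ge2$.*

*(i) For all small $\gamma$, $S_4(r)=C_4r^{\zeta_4}+o(r^{2\gamma})$ as $r\to0$, with $C_4>0$ and $\zeta_4$ a simple real zero-mode exponent. Moreover*
$$\lim_{\zeta_h\to2}\frac{\zeta_4}{\zeta_2}=\mu_1,\qquad \frac43<\mu_1<\frac32. \tag{7}$$

*(ii) Let $K>0$ differ from all the numbers $\mu_j+\frac32n$, $j,n\ge0$. The four-point exponents with $0\le\operatorname{Re}\zeta\le K\gamma$, divided by $\gamma$, converge with their multiplicities to those of these numbers that lie below $K$. For three points the same holds with $j=0$ only.*

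Section II introduces variables in which a configuration becomes a tree. Section III averages over the fast angles, and Section IV analyzes the resulting diffusion. Section V proves that the exponents converge. Section VI discusses the result, and the Appendix bounds $\mu_1$ and $\mu_2$.

## II. Transformation of Variables

Constants $c,C$ are independent of $\gamma$. We write $[\,\cdot\,]$ for quadratic variation.

### A. Heights and trees

The operator $\mathcal M$ generates the relative motion of $N$ particles. For a pair $e=ij$ let $\mathbf r_e=\mathbf r_i-\mathbf r_j$, $\mathbf n_e=\mathbf r_e/r_e$ and $\rho_e=r_e^\gamma$. The $\mathbf r_e$ are local martingales with covariance rates $C_{ee'}/(d(d-1)\gamma)$, where
$$C_{ij,kl}=D(\mathbf r_{il})+D(\mathbf r_{jk})-D(\mathbf r_{ik})-D(\mathbf r_{jl}). \tag{8}$$
Itô's formula gives
$$\mathrm d\rho_e=\mathrm dt+\sqrt{2\gamma\rho_e/d}\;\mathrm dW_e. \tag{9}$$
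This is a rescaled squared Bessel process of dimension $2d/\gamma>2$, so particles never collide.

Define
$$\epsilon=\gamma^{1/3},\qquad h_e=\rho_e/\epsilon^2.$$
We regard $h=(h_e)$ modulo a common additive constant, with norm $|h|=\max h_e-\min h_e$. By (9), $h$ is a martingale.

The triangle inequality gives $h_{ik}\le\max(h_{ij},h_{jk})+C\epsilon R^\gamma$. Limits of $h$ therefore lie in
$$\mathcal T_N=\{z:\ z_{ik}\le\max(z_{ij},z_{jk})\}/\text{constants}.$$
This is the space of rooted trees with $N$ labelled leaves [11], and $z_{ij}$ is the height at which leaves $i$ and $j$ join. Each binary topology is an open orthant, called a *cell*, whose coordinates are the lengths of the internal edges. The distance along the tree between the branch points of $e$ and $e'$ is
$$\ell_{ee'}(z)=2\max_{e''\subset e\cup e'}z_{e''}-z_e-z_{e'}.$$

### B. Estimates on the coefficients

Call a configuration *regular* if all $\rho_e$ lie in a fixed interval $[\frac12,C]$. For two pairs $e,e'$ write $\mathbf n,\mathbf n'$ for their directions, $r_*$ for the diameter of $e\cup e'$, and $\rho_*=r_*^\gamma$.

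**Lemma 1.** *(a) Uniformly over all configurations,*
$$\frac{C_{ee'}}{r_er_{e'}}=\frac{C^0+O(\gamma)}{\rho_*},\qquad C^0=2(d+1)(\mathbf n\cdot\mathbf n')I-2\mathbf n\otimes\mathbf n'-2\mathbf n'\otimes\mathbf n. \tag{10}$$

*(b) Near a regular configuration with separations $r_e^0$, use the coordinates $\mathbf w_e=\mathbf r_e/r_e^0$, where $e$ runs over a minimal spanning tree. In a ball of fixed radius, $\gamma\mathcal M$ has ellipticity at least $c\gamma$. A solution of $\mathcal MH=0$ with $|H|\le1$ in this ball satisfies $|\nabla_{\mathbf w}H|\le\gamma^{-C}$ in the ball of half the radius.*

*Proof.* By (8),
$$C_{ee'}=\int_0^1\!\!\int_0^1(\mathbf r_e\cdot\nabla)(\mathbf r_{e'}\cdot\nabla)D(\mathbf x)\,\mathrm da\,\mathrm db,\qquad \mathbf x=\mathbf r_{jl}+a\mathbf r_e-b\mathbf r_{e'}.$$
The integrand is $r_er_{e'}|\mathbf x|^{-\gamma}(C^0+O(\gamma))$. The function $\mathbf x$ is affine and $r_*/2\le\max|\mathbf x|\le r_*$. Hence $|\mathbf x|<\delta r_*$ on an area at most $C\delta$. This proves (a).

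Each edge on the spanning-tree path from $i$ to $j$ is no longer than $r_{ij}^0$. Thus $\mathbf r_{ij}$ changes by at most $Cr_{ij}^0|\delta\mathbf w|$, and $\mathbf x$ by at most $Cr_*|\delta\mathbf w|$. The area bound makes $|\mathbf x/r_*|^{-\gamma-1/2}$ integrable, uniformly. So the coefficients of $\gamma\mathcal M$ are bounded in $C^{1/2}$. There are no first-order terms.

For ellipticity, use
$$D(\mathbf r)=c_\gamma\int(1-\cos\mathbf q\cdot\mathbf r)(I-\hat{\mathbf q}\otimes\hat{\mathbf q})\,q^{-d-\zeta_h}\,\mathrm d\mathbf q,\qquad c_\gamma\asymp\gamma.$$
Take covectors $\mathbf p_i$ with $\sum\mathbf p_i=0$ and a divergence-free field $\mathbf V$. By Cauchy–Schwarz, the symbol of $\gamma\mathcal M$ is at least
$$c\gamma\,\Big|\sum\mathbf p_i\cdot\mathbf V(\mathbf r_i)\Big|^2\Big/\int|\hat{\mathbf V}|^2q^{d+\zeta_h}\,\mathrm d\mathbf q.$$
Removing an edge $e$ splits the points into two groups at distance at least $r_e^0/2$. Using at most $N$ divergence-free bumps of width comparable to $r_e^0$, we can make $\mathbf V$ vanish on one group and equal any prescribed vector of length $r_e^0$ on the other. The denominator is then $O(\rho_e)$, and the sum in the numerator is a chosen component of the covector dual to $\mathbf w_e$. This gives ellipticity $c\gamma$.

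Finally, change variables linearly so that the coefficient matrix is the identity at a given point. The interior Schauder estimate on a ball whose radius is a fixed power of $\gamma$ gives the gradient bound. ∎

### C. The angle between two separations

Let $\theta$ be the angle between $\mathbf n$ and $\mathbf n'$, and put
$$\sigma=\sin\theta,\qquad \bar k^2=\frac{d+1}{2d}\Big(\frac{\rho_*}{\rho_e}+\frac{\rho_*}{\rho_{e'}}-2\Big).$$
Since $\mathbf n\cdot C^0\mathbf n'=2(d-1)-2d\sigma^2$, Eq. (10) gives, on regular configurations,
$$\frac{\mathrm d}{\mathrm dt}[h_e-h_{e'}]=\frac4{(d-1)\epsilon}\,\frac{\rho_e\rho_{e'}}{\rho_*}\big(\sigma^2+O(\bar k^2+\gamma)\big). \tag{11}$$
For a function $\chi(\mathbf n,\mathbf n')$ it gives
$$\gamma\mathcal M\chi\simeq\frac1{d(d-1)}\Big\{(d+1)\Big(\frac{\Delta}{\rho_e}+\frac{\Delta'}{\rho_{e'}}\Big)+\frac{C^0:\nabla\nabla'}{\rho_*}\Big\}\chi. \tag{12}$$
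The derivatives are spherical, and $\simeq$ allows a pointwise error $C\gamma(|\nabla\chi|+|\nabla^2\chi|)$, with derivatives in both directions.

On functions of $\theta$, the operator $(d+1)(\Delta+\Delta')+C^0:\nabla\nabla'$ has leading coefficient $2d\sigma^2$ and maps $\cos\theta$ to $-2d\sigma^2\cos\theta$. It therefore equals $2d\sigma^2\partial_\theta^2$, and
$$\gamma\mathcal M\chi\simeq\frac{2\,\mathcal A_{\bar k}\chi}{(d-1)\rho_*},\qquad \mathcal A_k=(\sigma^2+k^2)\partial_\theta^2+(d-2)k^2\cot\theta\,\partial_\theta. \tag{13}$$

## III. Perturbation Theory near $\zeta_h=2$

A *tree diffusion* is a continuous process $z(t)$ in $\mathcal T_N$ with two properties:

- **(T1)** Each $z_e-z_{e'}$ is a martingale, with $\mathrm d[z_e-z_{e'}]=\sqrt{\ell_{ee'}(z)}\,\mathrm dt$.
- **(T2)** The process lies in a cell for almost every $t$.

**Proposition 2.** *Start $N$ particles with $|\max\rho_e-1|\le\epsilon$. For fixed $\bar t$ and $p\ge2$,*
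$$\mathbb E\sup_{t\le\bar t}|h(t)-h(0)|^p\le C(1+|h(0)|)^{p/2}. \tag{14}$$
*If $h(0)$ converges as $\gamma\to0$, the laws of $h$ are tight. Every limit has the form $z\big(c_d((1+t)^{3/2}-1)\big)$, where $z$ is a tree diffusion and $c_d>0$ depends only on $d$.*

The rest of this section is the proof.

### A. Inner and outer solutions

We turn the boundary-layer matching of [6–9] into a test function with a controlled error. Let $I_d=\pi/\int_0^\pi\sin^{d-2}\phi\,\mathrm d\phi$. Define the smooth even function $g$ by $g(0)=0$ and
$$g'(\tan\phi)=I_d\sin^{2-d}\phi\int_0^\phi\sin^{d-2}\phi'\,\mathrm d\phi'.$$
Then $(1+x^2)g''+(d-2)g'/x=I_d$, and $g'(x)=\pi/2+O(1/x)$ as $x\to\infty$. For $0<k\le1$ put
$$\chi_k=k\,g(\sigma/k)+\tfrac12\theta(\pi-\theta)-\tfrac\pi2\sigma. \tag{15}$$
This is a $C^2$ function of $(\mathbf n,\mathbf n')$. It and its gradient are $O(1)$, and its Hessian is $O(1/k)$.

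The operator $\mathcal A_k$ maps the first term of (15) to $I_dk\cos^2\theta-\sigma^3g'(\sigma/k)+O(k^2)$. It maps the other two to $-\sigma^2+\frac\pi2\sigma^3+O(k^2)$. Hence
$$\mathcal A_k\chi_k=I_dk-\sigma^2+O(k\sigma^2+k^2). \tag{16}$$

### B. Averaging

Let $Y=\sup_{t\le\bar t}|h(t)-h(0)|$. Equation (9) gives $\|Y\|_p\le C\epsilon^{-1/2}$ for every $p$, which proves (14) when $|h(0)|\ge1/\epsilon$. Otherwise all $\rho_e(0)$ are close to 1. The configuration then stays regular until $\bar t$, except with a probability smaller than every power of $\gamma$. We may therefore stop the process when it ceases to be regular.

Apply Itô's formula to $\epsilon^2\chi_k$ and use (13) and (16):
$$\int_{t_1}^{t_2}\frac{\sigma^2}\epsilon\big(1+O(k)\big)\frac{\mathrm dt}{\rho_*}=\int_{t_1}^{t_2}\Big\{\frac{I_dk}\epsilon+O\Big(\frac{|\bar k^2-k^2|+\gamma+k^3}{\epsilon k}\Big)\Big\}\frac{\mathrm dt}{\rho_*}+O(\epsilon^{1/2}). \tag{17}$$
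The last error consists of boundary terms $O(\epsilon^2)$ and a martingale with variance rate $O(\epsilon^4/\gamma)$. Its supremum over $t_1,t_2\le\bar t$ is $O(\epsilon^{1/2})$ in every $L^p$.

First take $k=\epsilon$. Since $\bar k^2\le C\epsilon^2|h|$, Eqs. (11) and (17) give
$$[h]_{t_2}-[h]_{t_1}\le C\int_{t_1}^{t_2}(1+|h|)\,\mathrm dt+O(\epsilon^{1/2}),$$
where $[h]=\sum[h_e-h_{e'}]$. The Burkholder–Davis–Gundy inequality yields $\mathbb EY^p\le C\,\mathbb E(1+|h(0)|+Y)^{p/2}$, and hence (14). The same bound makes the quadratic variations tight with continuous limits, so $h$ is tight.

Next divide $[0,\bar t]$ into short intervals. On the interval starting at $t_1$, use (17) with $k^2=\bar k^2(t_1)+\eta\epsilon^2$. Let $\gamma\to0$, then the mesh, and then $\eta$. By tightness, the effect is to replace $\sigma^2$ by $I_d\bar k$ in (11). Also $\rho_e\to1+t$, so every limit satisfies
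$$\frac{\mathrm d}{\mathrm dt}[h_e-h_{e'}]=\frac{4I_d}{d-1}\sqrt{\frac{d+1}{2d}}\,\sqrt{(1+t)\,\ell_{ee'}(h)}.$$
This is (T1) after the stated change of time.

### C. Comparable separations

A tree is binary exactly when no triple of leaves has three equal heights. Fix a triple, restrict $h$ to it, and let $y=|h|$. Property (T2) follows once we show, for the stopped process and a large fixed $C_0$,
$$\mathbb E\int_0^{\bar t}\mathbf 1_{y\le\delta}\,\mathrm dt\le C\sqrt\delta,\qquad C_0\epsilon\le\delta\le1. \tag{18}$$
By dyadic summation it suffices to bound $\mathbb E\int\varphi\,\mathrm dt$ by $C\sqrt\delta$ for two kinds of smooth cutoff $\varphi$ at scale $\delta$:

- a function of $h_{e'}-h_e$ supported in $[\delta/2,4\delta]$;
- for $\delta=C_0\epsilon$ only, a function of $h$ supported in $y\le4\delta$, with $e,e'$ any two sides.

Put $k=\epsilon\sqrt\delta$, so that $k^2\ge C_0\gamma$. On the support of $\varphi$ we have $y\le C\delta$ and $\bar k\le Ck$. We need two facts there.

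First, the diffusion coefficient of $\theta$ under $\gamma\mathcal M$ is comparable to $\sigma^2+k^2$. For the first kind of cutoff this follows from (13), since $\bar k\ge ck$ and $C_0$ is large. For the second kind the three sides are comparable, and we combine (13) with the lower bound $c\gamma$ of Lemma 1(b).

Second, $\gamma\mathcal M\sigma\ge-C(\sigma^2+k)$. For $\sigma\ge k$ this follows from (13). For $0<\sigma<k$, write $\sigma=|\mathbf n\wedge\mathbf n'|$ and use convexity of the norm. The right side of (12), applied to $\mathbf n\wedge\mathbf n'$, vanishes at $\mathbf n=\pm\mathbf n'$, so this bivector has drift $O(\sigma+\gamma)$.

Now let $\tilde\chi=k\tilde g(\sigma/k)$, with $\tilde g(0)=0$ and $\tilde g'(x)=e^{\Lambda\arctan x}-1$. For large fixed $\Lambda$,
$$\gamma\mathcal M\tilde\chi\ge e^{\Lambda\arctan(\sigma/k)}\big\{c\Lambda k(1-\sigma^2)-C(\sigma^2+k)\big\}\ge k-C'\sigma^2.$$
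Using (11) and $\delta\ge\epsilon$ for the terms with derivatives of $\varphi$, we obtain
$$\gamma\mathcal M(\varphi\tilde\chi)\ge k\varphi-C\,\mathbf 1_{y\le C\delta}\Big(k^2+\epsilon\frac{\mathrm d[h]}{\mathrm dt}\Big).$$
Tanaka's formula and (14) give $\mathbb E\int\mathbf 1_{y\le C\delta}\,\mathrm d[h]\le C\delta$. Thus $k\,\mathbb E\int\varphi\,\mathrm dt\le C(\gamma+k^2+\epsilon\delta)$. This proves (18) and the proposition. ∎

If $z(t)$ is a tree diffusion, so is $\eta^{-1}z(\eta^{3/2}t)$. From now on we multiply $h$ by a constant so that $c_d=1$. **This removes the dimension from the problem.**

## IV. Solution of the Limiting Problem

The class of tree diffusions is preserved by deleting leaves, and by restarting at a stopping time conditionally on the past. Tree diffusions with bounded starting points are tight, and their weak limits are again tree diffusions. To see that (T2) survives, note that $\ell_{ee'}=|z_e-z_{e'}|$ within a triple. The occupation-time formula, (T1) and (T2) then give (18) uniformly for all $\delta>0$.

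### A. Changes of topology

**Lemma 3.** *Suppose $z_{1j}(0)=z_{2j}(0)$ for all $j\ge3$. Almost surely there are arbitrarily small times at which $z_{12}<\min_{j\ge3}z_{1j}$.*

*Proof.* We first show that every tree diffusion visits every cell with positive probability. A tree metric is a squared Euclidean distance, and Euclidean distance is strictly conditionally negative definite on distinct points [12]. So (T1) defines a smooth nondegenerate diffusion inside each cell.

Suppose one cell is visited with positive probability and an adjacent cell is never visited. By the support theorem the process can come arbitrarily close to an interior point of their common facet. Restarting and taking a weak limit gives a tree diffusion that starts at that point and avoids the second cell.

At that point three branches meet. Choose leaves $i,j,l$, one from each, so that the avoided cell is locally given by $z_{ij}<z_{il}=z_{jl}$. Until the process leaves a neighbourhood, $z_{ij}-z_{il}$ and $z_{ij}-z_{jl}$ are nonnegative martingales starting at zero. They vanish, contradicting (T2). Since the cells are connected through facets, the claim follows.

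In the setting of the lemma, $z_{12}(0)\le\min_j z_{1j}(0)$, and only equality needs attention. Delete the leaves $j$ with $z_{1j}(0)>z_{12}(0)$. Among the other leaves $j\ge3$, keep one from each group that joins strictly below $z_{12}(0)$. This does not affect the conclusion, and the remaining process starts at the origin of its tree space.

Suppose that with positive probability $z_{12}\ge\min_jz_{1j}$ on an initial time interval. This event is determined at time $0+$, so conditioning on it leaves a tree diffusion. Rescale with $\eta\to0$ and take a weak limit. The limit satisfies the inequality for all time, so it avoids a cell. This is a contradiction. ∎

### B. Reduction to a wedge

For $N=4$ there are two types of cell:

- The *comb* $(((12)3)4)$ has an edge $a$ above $12$ and an edge $b$ above $123$.
- The *balanced* tree $((12)(34))$ has an edge $a$ above $12$ and an edge $b$ above $34$.

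By (T1), the variance rate of $p_1a+p_2b$ is
$$\sqrt a\,p_1^2\mp\big(\sqrt a+\sqrt b-\sqrt{a+b}\big)p_1p_2+\sqrt b\,p_2^2, \tag{19}$$
with the upper sign for the comb.

Label the leaves so that $z_{12}$ is smallest, and set
$$A=z_{34}-z_{12},\qquad B=\tfrac14(z_{13}+z_{14}+z_{23}+z_{24})-z_{12},\qquad x=A/B.$$
This identifies $\mathcal T_4$ modulo permutations with the wedge $0\le A\le2B$. Balanced trees have $(A,B)=(a-b,a)$ and fill $0\le x\le1$. Combs have $(A,B)=(a+b,a+b/2)$ and fill $1\le x\le2$.

For $0<x<2$ the lowest pair is unique, so $(A,B)$ is a local martingale. Near $x=0$, the combination $B-A/2$ is a fixed linear function of $z$, and $A=|z_{34}-z_{12}|$. Near $x=2$, the combination
$$5A-4B=z_{14}+z_{24}+z_{34}-z_{12}-z_{13}-z_{23}$$
is linear, and $2B-A$ is the spread of the heights of the triple $123$. Hence, away from the origin, the process is reflected along $(2,1)$ at $x=0$ and along $(4,5)$ at $x=2$.

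Write the covariance rate of $(A,B)$ as $B^{1/2}\Sigma(x)$, and put
$$\alpha=\Sigma_{11}-2x\Sigma_{12}+x^2\Sigma_{22},\qquad \beta=\Sigma_{12}-x\Sigma_{22}.$$
From (19),
$$\alpha\asymp\det\Sigma\asymp|1-x|^{1/2}(2-x)^{1/2},\qquad|\beta|\le C\alpha. \tag{20}$$

**Lemma 4.** *For $N=3,4$, the law of a tree diffusion modulo permutations is determined by its starting point. In particular it is strong Markov.*

*Proof.* For $N=3$ let $y=|z|$, so that $y^{3/2}=\frac12\sum|z_e-z_{e'}|^{3/2}$, summed over the three pairs of sides. By the Itô–Tanaka formula and (T2), $y^{3/2}$ has drift $\frac38$ and variance rate $\frac94y^{3/2}$. It is a multiple of a squared Bessel process, whose law is unique.

For $N=4$, first kill the process at the origin and use the time $\mathrm dt'=B^{-3/2}\mathrm dt$. Then $x$ is a reflected diffusion on $[0,2]$ with generator $\frac12\alpha\partial_x^2-\beta\partial_x$, and it spends no time at the zeros of $\alpha$. In natural scale it is a reflected Brownian motion with a time change determined by its path. Its law is therefore unique.

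Let $M$ be the martingale part of $x$. Then
$$\mathrm d\log B=\frac\beta\alpha\,\mathrm dM+\sqrt{\frac{\det\Sigma}\alpha}\,\mathrm dW-\tfrac12\Sigma_{22}\,\mathrm dt'+\text{fixed multiples of the reflection terms of }x.$$
The Brownian motion $W$ is orthogonal to $M$, and so is independent of $x$ by Knight's theorem. Thus the killed process is unique in law.

For the origin we use a contraction argument of the kind familiar from reflected Brownian motion in cones [13]. Fix $\omega>0$. For $\delta\le1$, let $\mathcal K_\delta(x,\cdot)$ be the hitting distribution on $B=2\delta$ of the killed process started on $B=\delta$, discounted by $e^{-\omega t}$. We claim
$$\mathcal K_\delta(x',\cdot)\ge c\,\mathcal K_\delta(x,\cdot)\qquad\text{for all }x,x',\delta.$$

Let $H$ be the discounted hitting probability of a given set, and suppose $H(x)>0$. By optional stopping, there is a continuous path from $x$ to $B=2\delta$ along which $H\ge H(x)/2$.

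Now start at $x'$. With probability at least $\frac12$, the angular coordinate visits both 0 and 2 during a fixed bounded interval of times $t'\ge1$. Given the angular path, $\log B$ is a known function plus an independent Brownian motion, whose speed is bounded above and below by (20). The known function is tight, uniformly in $x'$. So with probability at least $c$, in bounded time and before being stopped, the process crosses the wedge from side to side within $\delta<B<2\delta$. It must then meet the path. This proves the claim.

For a process started at the origin, let $\pi_\delta$ be the expected discounted counting measure of the points where its excursions first reach $B=\delta$. Then $\pi_{2\delta}=\pi_\delta\mathcal K_\delta$. By the claim and Birkhoff's theorem [14], the kernels have images of bounded diameter in Hilbert's projective metric and contract it uniformly. Hence the $\pi_\delta$ are determined up to one common factor.

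They determine the resolvent at the origin on all functions vanishing near the origin. By (T2), the total mass $1/\omega$ fixes the factor. The resolvent from any starting point is therefore unique. Since the class is closed under restarting, the law is unique as well. ∎

### C. Scale-invariant solutions

Call a continuous symmetric function $F$ *harmonic* if $F(z(t))$ is a martingale for every starting point.

**Lemma 5.** *For $N=4$, a nonzero harmonic function of the form $B^\nu\sum_l(\log B)^lg_l(x)$ exists exactly when $\nu$ is one of the $\mu_j$. It contains no logarithm and is unique up to a factor. For $N=3$ the only such functions are constants.*

*Proof.* If $\operatorname{Re}\nu\le0$, continuity at the origin leaves only constants. For $N=3$ the only other candidate is $y$. It is excluded because a nonnegative martingale starting at zero vanishes.

Let $N=4$, $\operatorname{Re}\nu>0$ and $\lambda=\nu-1$. The function $B^\nu g(x)$ gives a local martingale away from the origin exactly when $g'$ is absolutely continuous and
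$$\alpha g''+2\lambda\beta g'+\nu\lambda\Sigma_{22}g=0,\qquad g'(0)=-\tfrac\nu2g(0),\quad g'(2)=\tfrac{5\nu}6g(2). \tag{21}$$
Sufficiency follows from Itô–Tanaka and (T2). For necessity, solve the equation on short intervals with the boundary values of $g$, and apply optional stopping.

Let $\psi=e^{\lambda\int_0^x\beta/\alpha}\,(g',\,\nu g-xg')$, which is a multiple of the gradient of $B^\nu g$. Then (21) becomes
$$\psi'=\lambda\begin{pmatrix}0&-1\\1&0\end{pmatrix}\frac\Sigma\alpha\,\psi,\qquad\psi(0)\perp(2,1),\quad\psi(2)\perp(4,5). \tag{22}$$
The matrix $\Sigma/\alpha$ is integrable and positive definite almost everywhere. So (22) is self-adjoint and its eigenvalues are real.

For real $\lambda$, the polar angle of $\psi$ has derivative $\lambda\,\psi\cdot\Sigma\psi/(\alpha|\psi|^2)$. Its final value therefore has a strictly positive $\lambda$-derivative, and the characteristic function has only simple zeros. A logarithmic solution would require a double zero, so there is none.

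To exclude $0<\nu\le1$, put $\varrho=g'/(\nu g)$. Then
$$\varrho'=-\varrho^2-\lambda(\alpha\varrho^2+2\beta\varrho+\Sigma_{22})/\alpha\ge-\varrho^2,\qquad\varrho(0)=-\tfrac12.$$
Thus $\varrho\ge1/(x-2)$ and $g$ keeps its sign. We would again have a nonnegative martingale starting at zero.

Conversely, let $\nu>1$. The submartingale $|z|$ has $O(1/\delta)$ expected upcrossings of $[0,\delta]$ in bounded time. They contribute $O(\delta^{\nu-1})$ to the expected change of $F$, which tends to zero with $\delta$. So every solution of (21) is harmonic.

It remains to identify the eigenvalues. Let $\mathcal Q$ denote the form (19). In the coordinates $(a,b)$, the ratio $q=F_a/F_b$ obeys
$$\mathrm dq=-\lambda\,\frac{\mathcal Q(q,1)}{\mathcal Q(b,-a)}\,(b\,\mathrm da-a\,\mathrm db).$$
With $a=u^2$ and $b=v^2$ this is (5), and the reflection conditions give its initial values. At $x=1$ we have $F_a=F_A+F_B$ on both sides. Also $F_b=F_A+F_B/2$ for the comb and $F_b=-F_A$ for the balanced tree. Continuity of the gradient is therefore (6). ∎

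## V. Convergence of the Scaling Exponents

Proposition 2 concerns bounded times, whereas exponents describe infinitely many scales. We now justify exchanging the two limits. Throughout, $N=3$ or 4.

### A. Compactness

We use the shape-transition operator of Gat and Zeitak [15]. For a configuration $X$ with $R=1$, let $\tau_s$ be the first time at which $R^\gamma=e^s$, and set
$$Q_sf(X)=\mathbb E_Xf\big(e^{-s/\gamma}X(\tau_s)\big).$$
This is a semigroup on bounded measurable functions invariant under isometries and permutations. By optional stopping and interior regularity, $R^\zeta f$ with $\operatorname{Re}\zeta\ge0$ is a zero mode exactly when $Q_sf=e^{-s\zeta/\gamma}f$ for all $s$.

We use the norm $\|f\|=\sup|f|/\mathcal W$, with $\mathcal W=(1+|h|)^p$. The corresponding semigroup on continuous symmetric functions on $\mathcal T_N$ is
$$P_sf(z)=\mathbb E_zf\big(e^{-s}z(e^{3s/2}-1)\big). \tag{23}$$

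Write $f_\gamma\to f$ if the norms are bounded and $f_\gamma(X_\gamma)\to f(z)$ whenever $h(X_\gamma)\to z$. By (9), $\tau_s\to e^s-1$, and $\tau_s>e^s$ has probability smaller than every power of $\gamma$. Proposition 2 and Lemma 4 therefore give
$$f_\gamma\to f\ \Longrightarrow\ Q_sf_\gamma\to P_sf,\qquad (Q_s\mathcal W)^{1/p}\le e^{-s}|h|+C(1+|h|)^{1/2}. \tag{24}$$

The next lemma shows that no slow variable is missed by the tree.

**Lemma 6.** *Fix $s>0$. If $h(X_\gamma)$ and $h(\tilde X_\gamma)$ converge to the same tree $z$, then*
$$\sup_{\|f\|\le1}|Q_sf(X_\gamma)-Q_sf(\tilde X_\gamma)|\to0.$$

*Proof.* By (24) with $2p$ in place of $p$, we may truncate $f$ and assume $|f|\le1$. The expectation defining $Q_sf$ extends to a solution $H$ of $\mathcal MH=0$ in $R^\gamma<e^s$, with $|H|\le1$. Say that a sequence of configurations *realizes* $z$ if $h\to z$ and $R^\gamma=1+o(\epsilon^2)$. Changing separations by bounded factors preserves this property.

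Suppose first that two realizations differ only in particle 1. Call its second position particle 0, and run all $N+1$ particles together. Both $N$-particle subsystems have the correct law. Put
$$\Gamma=\min_{j\ge2}h_{1j}-h_{01}.$$
Along a subsequence, $\Gamma(0)$ converges in $[0,\infty]$. If the limit is positive, stop at once. If it is zero, apply Proposition 2 and Lemma 3 to the $N+1$ particles. With probability as close to one as we wish, $\Gamma$ then reaches some fixed $\delta>0$ within a short time, while both subsystems are regular and far from exit. Stop at that moment.

At the stopping time,
$$r_{01}\le e^{-c\delta/\epsilon}\min_{j\ge2}r_{1j}.$$
By Lemma 1(b), the two values of $H$ differ by at most $C\gamma^{-C}e^{-c\delta/\epsilon}$, which tends to zero. Optional stopping proves the assertion for such a pair.

It remains to connect $X$ to $\tilde X$ by moving one particle at a time through realizations of $z$.

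If $z$ is in a balanced cell, relabel within its two pairs so that $r_{13}=\tilde r_{13}=1$. Superpose these segments, and then move particles 2 and 4.

In all other cases we can label the leaves so that $z_{ij}=\max(z_{1i},z_{1j})$ for $i,j\ne1$. Superpose the two positions of particle 1. Rotate $\tilde X$ about this point until each of its directions from that point makes an angle at least $c$ with each direction of $X$. Then $|\mathbf r_i-\tilde{\mathbf r}_j|\asymp\max(r_{1i},\tilde r_{1j})$, so every mixed configuration realizes $z$. ∎

Fix $s_0>0$, write $Q=Q_{s_0}$ and $P=P_{s_0}$, and choose $p$ with $2e^{-ps_0}<e^{-Ks_0}$. Cover a large ball of $\mathcal T_N$, modulo permutations, by small neighbourhoods of finitely many points $z_a$. Take continuous symmetric functions $\varphi_a(h)\ge0$ supported in them, whose sum is at most one and equals one near that ball. Choose configurations $X_a$ with $h(X_a)\to z_a$, and decompose
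$$Qf=\sum_aQf(X_a)\,\varphi_a+\mathcal N_\gamma f,\qquad Pf=\sum_aPf(z_a)\,\varphi_a+\mathcal Nf.$$
Outside the ball use (24), and inside it use Lemma 6. For a large ball, a fine cover and small $\gamma$, this gives $\|\mathcal N_\gamma\|\le2e^{-ps_0}$. The bound passes to $\mathcal N$ by (24).

In $|w|>2e^{-ps_0}$, the spectrum of $Q$ thus consists of the zeros of the finite determinant
$$\det\big(\delta_{ab}-Q(w-\mathcal N_\gamma)^{-1}\varphi_b\,(X_a)\big),$$
and their orders are the algebraic multiplicities [16]. By (24), the Neumann series of each entry converges term by term, and locally uniformly, to its counterpart for $P$. Hurwitz's theorem shows that the eigenvalues of $Q$ in this region converge to those of $P$, with multiplicities.

### B. The limiting spectrum

Let $\mathcal E$ be the spectral subspace of $P$ for eigenvalues of modulus at least $e^{-Ks_0}$. It is finite dimensional, and on it $P_s=e^{-sG}$ for a matrix $G$. Let $\mathcal E_\nu$ be the generalized eigenspaces of $G$. We find them using towers like the slow modes of [17].

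Call $U(t,z)$, $t\ge1$, *admissible* if:

- $U(t_0+t,z(t))$ is a martingale for every $t_0\ge1$ and every starting point;
- $f_s(z)=U(e^{3s/2},e^sz)$ is continuous and symmetric, with norm $O(e^{K's})$ for every $K'>K$.

By scaling, the first condition says $f_s=P_{s'}f_{s+s'}$. Letting $s'\to\infty$ shows that $f_s$ has no component complementary to $\mathcal E$. The admissible functions are therefore exactly those with $f_s=e^{sG}f$, $f\in\mathcal E$.

Time shifts preserve admissibility, so $\partial_t$ acts on $\mathcal E$. The matrix $G$ generates the dilations $U\mapsto U(e^{3s/2}t,e^sz)$. Hence $\partial_t$ maps $\mathcal E_\nu$ to $\mathcal E_{\nu-3/2}$. In particular every admissible $U$ is a polynomial in $t$. The kernel of this map consists of the harmonic functions of Lemma 5.

The map is also onto when $\operatorname{Re}\nu\le K$. If $U\in\mathcal E_{\nu-3/2}$ is nonzero, then $\nu\ge3/2$ by the preceding paragraph. Seek a preimage
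$$\int_0^tU(t',z)\,\mathrm dt'+V(z).$$
The generator must map $V$ to $-U(0,\cdot)$, which is $B^{\nu-3/2}$ times a polynomial in $\log B$. This is the inhomogeneous version of (21). Its resolvent is meromorphic in $\nu$, so it has a solution equal to $B^\nu$ times a polynomial in $\log B$. Since $\nu>1$, the upcrossing argument of Lemma 5 shows that the origin contributes nothing. For $N=3$, $V$ is a multiple of $y^\nu$.

We conclude that
$$\dim\mathcal E_\nu=\dim\mathcal E_{\nu-3/2}+\#\{j:\mu_j=\nu\},$$
with only $j=0$ allowed for $N=3$. The eigenvalues of $G$ are therefore the numbers $\mu_j+\frac32n$.

On the corresponding spectral subspace of $Q$, the semigroup $Q_s$ is likewise a matrix exponential, with rates $\zeta/\gamma$. Section V A gives their number and the limits of their real parts. It also gives $e^{-is_0\operatorname{Im}\zeta/\gamma}\to1$ for every $s_0>0$. Integrating over $s_0\in(0,1)$ shows that $\operatorname{Im}\zeta/\gamma\to0$. This proves part (ii) of the Theorem.

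### C. The structure function

The Appendix shows that $4/3<\mu_1<3/2$ and $\mu_2>2$. Choose $2<K<\min(\mu_2,\mu_1+\frac32)$, and fix a small $\gamma$. Constants in this subsection may depend on $\gamma$.

There are exactly three four-point exponents with $0\le\operatorname{Re}\zeta\le K\gamma$:
$$0,\qquad\zeta_4\simeq\mu_1\gamma,\qquad\zeta_3\simeq\tfrac32\gamma.$$
They are simple, and hence real, because the spectrum is invariant under conjugation.

The third mode, $Z_3$, is the sum of the three-point mode over the four triples. That sum cannot vanish identically, since the inclusion matrix of 3-subsets in 4-subsets of a 7-set is invertible [18].

By (4),
$$\mathcal M\mathcal F_4=-\Phi(0)\sum_e\big(\mathcal F_2(0)-\Phi(0)\rho_e\big)+O(R^2).$$
By (9), the explicit term equals $\mathcal M\mathcal G$, where $\mathcal G$ is a sum of quadratic polynomials in the individual $\rho_e$. Put $f_s(X)=(\mathcal F_4-\mathcal G)(e^{-s/\gamma}X)$ on $R=1$. The mean exit time from $R\le1$ is at most one, so Dynkin's formula gives
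$$f_{s+s'}=Q_{s'}f_s+O(e^{-2s/\gamma}).$$
Iterate this with $s'=1$ and project on the spectral subspaces. Since $2/\gamma>K$, we obtain, uniformly in the shape,
$$\mathcal F_4=\mathcal G+a_0+a_3Z_3+a_4Z_4+O(R^{K\gamma}). \tag{25}$$

Now take a difference in each of the four arguments. The terms $\mathcal G$, $a_0$ and $Z_3$ drop out, since each is a sum of functions of at most three points. Therefore
$$r^{-\zeta_4}\Big\langle\prod_{i=1}^4\big(T(r\mathbf x_i)-T(r\mathbf x_i')\big)\Big\rangle$$
converges as $r\to0$, with error $O(r^{K\gamma-\zeta_4})$, uniformly over bounded sets of eight distinct points.

The field $T$ is continuous in mean square and has bounded sixth moment, so it is continuous in $L^4$. The uniform convergence thus extends to coincident points, and
$$S_4(r)=C_4r^{\zeta_4}+O(r^{K\gamma}).$$
Finally, $S_4\ge S_2^2\ge cr^{2\gamma}$ and $K>2$. This forces $C_4>0$ and proves part (i). ∎

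## VI. Conclusions

In every dimension, the flatness anomaly near the Batchelor limit is
$$2\zeta_2-\zeta_4=(2-\mu_1)\gamma+o(\gamma),\qquad\tfrac12<2-\mu_1<\tfrac23.$$
This bears on earlier work in three ways.

(i) Kraichnan's linear closure [1] predicts an anomaly $2\gamma^2/d+O(\gamma^3)$. It is therefore incorrect near $\zeta_h=2$ in every dimension.

(ii) The coefficient $0.06$ in the fit of [2] is not the limiting slope. The fit itself gives about $0.63\gamma$ at $\gamma=1/4$. The small parameter in our analysis is $\gamma^{1/3}$, which suggests slow convergence, but we have not proved a rate.

(iii) The three-point case, which we needed in order to identify $Z_3$, gives exponents linear in $\gamma$ in place of the square-root laws of [8,9]. For $d=2$ and $\eta=\log(r_{\max}/r_{\min})$, our limiting equation reads
$$\sqrt{3\gamma\eta}\,f''-\gamma\eta f'+\zeta f=0.$$
Without the middle term this is Eq. (4.14) of [9]. That term becomes important at $\eta\sim\gamma^{-1/3}$ and fixes the spectrum.

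Proposition 2 and Lemma 3 hold for every $N$. We have proved uniqueness of the tree diffusion and convergence of the spectrum only for $N\le4$, so the limits of the higher ratios $\zeta_N/\zeta_2$ are not determined here.

## Appendix: Bounds on the Eigenvalues

Let $\phi_\pm=\arctan q_\pm(\pi/2)$, continued through poles. Inequalities for $q_\pm$ below refer to these continued angles. Both angles decrease with $\lambda$, starting from $(\arctan\frac13,\frac\pi4)$ at $\lambda=0$.

Condition (6) defines decreasing curves in the $(\phi_+,\phi_-)$ plane, and the $j$th is crossed at $\lambda_j$. The first passes through $(q_+,q_-)=(0,0)$, $(-\frac23,\frac14)$ and $(-\frac8{11},\frac4{15})$. The second passes through $(\phi_+,\phi_-)=(\arctan\frac23-\pi,\,-\arctan\frac12)$.

Put $\hat m=m/u=1-\tan(\vartheta/2)$, so that $1-\frac23\vartheta\le\hat m\le1$. The comb equation is $q'=-2\lambda V$, with
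$$V=\frac{uq^2-mq+v}{1-m^2/2}=1+\frac{u\,(q^2-\hat mq-1+v)}{1-m^2/2},\qquad0\le m\le\sqrt2-1.$$
By convexity in $q$,
$$V\le1\quad\text{for}\quad v-1\le q\le\hat m. \tag{A1}$$

For the balanced equation use $\tau=\cot\vartheta\in[0,1]$. Then $\hat m=1+\tau-\sqrt{1+\tau^2}$ lies between $\tau-\frac12\tau^2$ and $\tau-\frac25\tau^2$. The equation becomes
$$\mathcal R[q]:=(1-\hat m\tau+\tau^3)\frac{\mathrm dq}{\mathrm d\tau}-2\lambda(q^2+\hat mq+\tau)=0,\qquad q|_{\tau=1}=1.$$
A trial function with $\mathcal R\ge0$ that starts at or below $q_-$ stays below it as $\tau$ decreases. The reverse holds for $\mathcal R\le0$.

### 1. The value $\lambda=1/3$

The line $\frac13-\frac23\vartheta$ stays in the range (A1), since $\frac23\vartheta+\cos\vartheta<\frac43$. Hence $q_+(\pi/2)\ge(1-\pi)/3>-\frac8{11}$.

For $q=(4+\tau+10\tau^2)/15$, the upper bound on $\hat m$ gives
$$675\,\mathcal R\ge\tau(4\tau-3)^2(73\tau+36)+13-10\tau+18\tau^2+11\tau^3+12\tau^4>0.$$
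Hence $q_-(\pi/2)\ge\frac4{15}$. The first curve has not been reached, so $\lambda_1>\frac13$.

### 2. The value $\lambda=1/2$

Since $q_+\le\frac13$, we have $V\ge v-u/3$, and so $q_+(\pi/6)<-0.12$. From then on $V\ge v+uq_+^2$. This gives $q_+\le0.38-u$, and thus $q_+^2\ge0.23$ on $[\pi/3,\pi/2]$. Therefore $q_+(\pi/2)\le-0.62-0.115<-\frac23$. Passing a pole would only lower $\phi_+$ further.

For $q=\frac14+\frac34\tau^2$, the lower bound on $\hat m$ gives
$$-16\,\mathcal R\ge(1-2\tau)^2+3\tau^3(12-11\tau)\ge0.$$
Hence $q_-(\pi/2)\le\frac14$. The first curve has been crossed, so $\lambda_1<\frac12$.

### 3. The value $\lambda=1$

Let $\tau_0=\sqrt2-1$. On $[\tau_0,1]$ take $q=(3\tau^2-1)/(3-\tau^2)$, for which
$$(3-\tau^2)^2\,\mathcal R=2(6\tau^2-1-\tau^4)(1+\tau-3\hat m)\ge0.$$
Its value at $\tau_0$ is $-\tau_0^2$. On $[0,\tau_0]$ take $q=-\frac12(1-\tau-\tau^2)$, which equals $-\tau_0/2<-\tau_0^2$ at $\tau_0$. For this function
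$$\mathcal R=\tfrac12\tau^2(1-\tau+\tau^2)+\hat m\big(1-\tfrac32\tau-2\tau^2\big)\ge0.$$
Hence $q_-(\pi/2)\ge-\frac12$.

For the comb, the quadratic form in the numerator of $V$ has largest eigenvalue $\frac12(1+m+\sqrt{1-2m})\le1-m^2/4$. So $\arctan q_+$ decreases at a rate below $2.094$. Since
$$2.094\cdot\tfrac\pi4<1.645<\arctan\tfrac13+\arctan4,$$
we get $q_+(\pi/4)>-4$.

Let $\tilde q$ solve the comb equation with $\tilde q(0)=\frac32$. Along the line $q=1.5-2.2\vartheta$, $0\le\vartheta\le\pi/4$, we have $V\le1.1$. Indeed, where $q<0$ the line lies in the range (A1), and where $q\ge0$,
$$V-1\le1.5\,\vartheta\,(0.5-1.5\vartheta)_+/0.9<0.1.$$
Thus $\tilde q(\pi/4)\ge1.5-0.55\pi>-\frac14$.

The comb equation is invariant under $(\vartheta,q)\mapsto(\pi/2-\vartheta,1/q)$. So $-\pi/2-\arctan\tilde q(\pi/2-\vartheta)$ is the angle of another solution. By the last two bounds it lies below $\arctan q_+$ at $\pi/4$, and hence also at $\pi/2$. This gives $\phi_+>\arctan\frac23-\pi$. The second curve has not been reached, so $\lambda_2>1$.

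## References

1. R. H. Kraichnan, Phys. Fluids **11**, 945 (1968); Phys. Rev. Lett. **72**, 1016 (1994).
2. U. Frisch, A. Mazzino, A. Noullez and M. Vergassola, Phys. Fluids **11**, 2178 (1999); cond-mat/9810074.
3. V. Hakulinen, Commun. Math. Phys. **235**, 1 (2003); Y. Le Jan and O. Raimond, Ann. Probab. **30**, 826 (2002).
4. K. Gawędzki and A. Kupiainen, Phys. Rev. Lett. **75**, 3834 (1995).
5. M. Chertkov, G. Falkovich, I. Kolokolov and V. Lebedev, Phys. Rev. E **52**, 4924 (1995).
6. B. I. Shraiman and E. D. Siggia, C. R. Acad. Sci. Paris, Sér. II **321**, 279 (1995); Phys. Rev. Lett. **77**, 2463 (1996).
7. A. Pumir, B. I. Shraiman and E. D. Siggia, Phys. Rev. E **55**, R1263 (1997).
8. O. Gat, V. S. L'vov and I. Procaccia, Phys. Rev. E **56**, 406 (1997); chao-dyn/9701016.
9. E. Balkovsky, G. Falkovich and V. Lebedev, chao-dyn/9612017.
10. L. Li, A. L. P. Considera and S. Thalabard, arXiv:2608.29321.
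11. L. J. Billera, S. P. Holmes and K. Vogtmann, Adv. Appl. Math. **27**, 733 (2001).
12. I. J. Schoenberg, Ann. Math. **38**, 787 (1937).
13. S. R. S. Varadhan and R. J. Williams, Commun. Pure Appl. Math. **38**, 405 (1985); Y. Kwon and R. J. Williams, Trans. Amer. Math. Soc. **327**, 739 (1991).
14. G. Birkhoff, Trans. Amer. Math. Soc. **85**, 219 (1957).
15. O. Gat and R. Zeitak, Phys. Rev. E **57**, 5511 (1998).
16. T. Kato, *Perturbation Theory for Linear Operators* (Springer, 1976), Ch. IV, §6.
17. D. Bernard, K. Gawędzki and A. Kupiainen, J. Stat. Phys. **90**, 519 (1998).
18. D. H. Gottlieb, Proc. Amer. Math. Soc. **17**, 1233 (1966).
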